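\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=1in]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\DeclareMathOperator{\lk}{lk}
\newcommand{\kk}{\Bbbk}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}

\title{The multigraded Lefschetz property of homology spheres\\ outside characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Oba proved the multigraded strong Lefschetz property for $\bm a$-balanced homology spheres over $\F_2$ and conjectured it over every infinite field. We extend the theorem to every prime $p$, in a range of degrees depending on $p$, and disprove the conjecture in every characteristic other than $2$. In particular, there is a $6$-dimensional rational homology sphere none of whose Artinian reductions has the weak Lefschetz property. For homology $(d-1)$-spheres over $\F_p$ and $i<d/2$, the generic map $\times\ell:A_i\to A_{i+1}$ is always injective if $i\le\frac{d-3}{p}+1$, and need not be if $i\ge\frac{d-3}{p}+2$.
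\end{abstract}

\noindent\textbf{\textit{Keywords---}} Lefschetz property, Stanley--Reisner ring, balanced complex, homology sphere, van Kampen complex

\section{Introduction}

The known proofs of the $g$-theorem for spheres rest on a Lefschetz property of the Stanley--Reisner ring \cite{Adi,PP,KX}. The proof of Papadakis and Petrotou \cite{PP} works in characteristic $2$, so it applies to homology spheres over $\F_2$. This paper studies what remains true over other fields.

Let $\bm a\in\N_+^m$ and $d=|\bm a|=a_1+\dots+a_m$. A $(d-1)$-dimensional complex $\Delta$ with a coloring $\kappa:V(\Delta)\to[m]$ is \emph{$\bm a$-balanced} if no face has more than $a_j$ vertices of color $j$. Its Stanley--Reisner ring then has $\N^m$-graded Artinian reductions $A$ \cite{Sta79}. Following Oba \cite{Oba}, $A$ has the \emph{multigraded strong Lefschetz property} if, for some $\ell_j\in A_{\bm e_j}$, all the maps
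\[
\times\bm\ell^{\bm a-2\bm b}:A_{\bm b}\to A_{\bm a-\bm b}\qquad(2\bm b\le\bm a)
\]
are bijective. Here $\bm\ell^{\bm t}=\prod_j\ell_j^{t_j}$. Oba proved this for the generic reduction when $\Delta$ is a homology sphere over $\F_2$ and the field has characteristic $0$ or $2$ \cite[Theorem 1.1]{Oba}, and conjectured it for homology spheres over any infinite field. The case $m=1$ is the algebraic $g$-conjecture for homology spheres. In that case Karu, Larson and Stapledon \cite[Theorem 1.4]{KLS} showed that $\times\ell^{d-pi}$ is injective on $A_i$ in characteristic $p$.

Our first result extends Oba's theorem to all primes. Define the \emph{excess} of $\bm c\in\N^m$ by
\[
\epsilon(\bm c)=\sum_{j=1}^m\max\{c_j-a_j,0\}.
\]

\begin{theorem}\label{thm:main}
Let $p$ be a prime, let $\kk$ be a field of characteristic $0$ or $p$, and let $(\Delta,\kappa)$ be an $\bm a$-balanced homology sphere over $\F_p$. Let $A$ be the generic $\N^m$-graded Artinian reduction of $\kk[\Delta]$ and put $\ell_j=\sum_{\kappa(v)=j}x_v$. If $\bm b,\bm t\in\N^m$ satisfy
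\[
\bm b+\bm t\le\bm a\qquad\text{and}\qquad\epsilon(p\bm b+\bm t)\le p-2,
\]
then $\times\bm\ell^{\bm t}:A_{\bm b}\to A_{\bm b+\bm t}$ is injective. In particular, the flag $h$-numbers satisfy $h_{\bm b}\le h_{\bm b+\bm t}$.
\end{theorem}

For $p=2$ this is Oba's theorem. For $m=1$ and $i\ge1$ it raises the exponent $d-pi$ of \cite{KLS} to $d-pi+p-2$. This gain makes the result independent of $p$ in degree one.

\begin{corollary}\label{cor:one}
Let $(\Delta,\kappa)$ be an $\bm a$-balanced homology sphere over an arbitrary field $\kk$, with $A$ and $\ell_j$ as above. Then $\times\bm\ell^{\bm a-2\bm b}:A_{\bm b}\to A_{\bm a-\bm b}$ is bijective whenever $2\bm b\le\bm a$ and $|\bm b|\le1$.
\end{corollary}

In higher degrees the dependence on $p$ cannot be removed. Call an $\bm a$-balanced homology sphere over $\kk$ \emph{$\bm b$-degenerate} if, for every $\N^m$-graded Artinian reduction $A$ over any extension field of $\kk$ and every choice of $\ell_j\in A_{\bm e_j}$, some nonzero element of $A_{\bm b}$ is annihilated by all the $\ell_j$.

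\begin{theorem}\label{thm:counter}
Let $\kk$ be a field of characteristic different from $2$. Let $2\bm b\le\bm a$, $d=|\bm a|$ and $i=|\bm b|$. If $2i<d\le3i-2$, then there is a $\bm b$-degenerate $\bm a$-balanced homology sphere over $\kk$.
\end{theorem}

Thus Oba's conjecture holds over $\kk$ if and only if $\kk$ has characteristic $2$. For $m=1$, $d=7$ and $i=3$ we obtain a homology $6$-sphere for which $\times\ell:A_3\to A_4$ is never bijective, so even the weak Lefschetz property fails. The construction is elementary and starts from a quotient $S^6/(\mathbb Z/2)^2$.

Theorem~\ref{thm:counter} contradicts the hard Lefschetz theorem in arbitrary characteristic announced in \cite[Theorem I]{APP}. It also contradicts the statements of \cite{Adi} on rational homology spheres, when this term has the meaning recalled in Section~2. It does not affect the characteristic $2$ results of \cite{APP,KX,PP}. It also says nothing about triangulations of $S^{d-1}$, since our examples are not homology spheres over $\F_2$.

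A second construction, which uses surgery, gives examples adapted to each prime.

\begin{theorem}\label{thm:sharp}
Let $p$ be an odd prime and let $\kk$ have characteristic $0$ or $p$. Let $2\bm b\le\bm a$, $d=|\bm a|$ and $i=|\bm b|$. If $2i<d\le p(i-2)+3$, then there is an $\bm a$-balanced homology sphere over $\F_p$ that is $\bm b$-degenerate over $\kk$.
\end{theorem}

For $m=1$, the two directions leave at most one degree undecided.

\begin{corollary}\label{cor:range}
For $i<d/2$, consider the following assertion: in the generic Artinian reduction of every homology $(d-1)$-sphere over $\kk$, the map $\times\ell:A_i\to A_{i+1}$ is injective for some $\ell\in A_1$.
\begin{itemize}
\item[(i)] In characteristic $p$, it is true for $i\le\frac{d-3}{p}+1$ and false for $i\ge\frac{d-3}{p}+2$.
\item[(ii)] In characteristic $0$, it is true for $i\le1$ and false for $i\ge3$.
\end{itemize}
\end{corollary}

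We do not settle the remaining degree in general. We also do not decide whether the numerical $g$-conjecture holds for homology spheres over every field.

Section~2 fixes notation. Section~3 contains two lemmas on derivations, and Section~4 deduces Theorem~\ref{thm:main} from them. Theorem~\ref{thm:counter} is proved in Section~5, which can be read directly after Section~2. Theorem~\ref{thm:sharp} is proved in Section~6.

\section{Preliminaries}

We refer to \cite{Sta} for the standard facts in this section.

\subsection{Homology spheres}

A $(d-1)$-dimensional simplicial complex $\Delta$ is a \emph{homology sphere} over $\kk$ if
\[
\widetilde H_*(\lk_\Delta F;\kk)\cong\widetilde H_*(S^{d-1-|F|};\kk)
\]
for every face $F$, including $F=\emptyset$. This property depends only on the underlying space and on the characteristic of $\kk$, and it passes to links. A homology sphere over $\F_p$ is one over $\mathbb Q$. A homology sphere over $\mathbb Q$ is one over $\F_p$ for all but finitely many $p$. If $v$ is a vertex of a homology sphere, then the subcomplex $\Delta-v$ of faces not containing $v$ is $\kk$-acyclic.

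A \emph{simplicial cell complex} is a regular CW complex whose closed cells are simplices; different cells may have the same vertices. We write $[n_1]*\dots*[n_r]$ for the join of discrete sets of sizes $n_1,\dots,n_r$. The \emph{van Kampen complex} $[3]^{*r}$ is the case $n_1=\dots=n_r=3$.

\subsection{Artinian reductions}

Let $(\Delta,\kappa)$ be an $\bm a$-balanced homology sphere over $\kk$. Grade $\kk[\Delta]=\kk[x_v:v\in V(\Delta)]/I_\Delta$ by $\deg x_v=\bm e_{\kappa(v)}$. An \emph{$\N^m$-graded Artinian reduction} $A$ is the quotient by an $\N^m$-homogeneous linear system of parameters $\theta_1,\dots,\theta_d$. Exactly $a_j$ of the parameters have degree $\bm e_j$, and $\dim A_{\bm b}=h_{\bm b}$. The ring $\kk[\Delta]$ is Gorenstein, so the parameters form a regular sequence and $A$ satisfies \emph{Poincar\'e duality}: $A_{\bm c}=0$ unless $\bm c\le\bm a$, and the pairings $A_{\bm c}\times A_{\bm a-\bm c}\to A_{\bm a}\cong\kk$ are perfect.

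To define the \emph{generic} reduction, partition $[d]$ into sets $\mathcal I_j$ of size $a_j$. Adjoin to $\kk$ an indeterminate $\xi_{k,v}$ for each vertex $v$ and each $k\in\mathcal I_{\kappa(v)}$, and call the resulting field $\widetilde\kk$. Put
\[
\theta_k=\sum_{\kappa(v)=j}\xi_{k,v}x_v\quad(k\in\mathcal I_j),\qquad R=\widetilde\kk[\Delta],\qquad J=(\theta_1,\dots,\theta_d),\qquad A=R/J.
\]
By regularity, $J^e/J^{e+1}$ is a free $A$-module on the monomials $\theta^\alpha$ with $|\alpha|=e$.

\section{Derivations and powers of the parameter ideal}

In this section $\kk$ has characteristic $p$, and $R$, $J$, $A$ are as above. Let $\partial_{k,v}=\partial/\partial\xi_{k,v}$ act on the coefficients of elements of $R$. This is a derivation of $R$. It sends $\theta_k$ to $x_v$ and kills the other parameters, the $\ell_j$, and all $p$-th powers. In particular it preserves the ideal $J^{[p]}=(\theta_1^p,\dots,\theta_d^p)$.

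Differentiating with respect to the parameters is the idea of Papadakis and Petrotou \cite{PP}. It was developed in \cite{KX,Oba,KLS} and related to the Frobenius map in \cite{AKOPP}. Those papers differentiate the evaluation map of $A$. We work in $R$ and keep track of powers of $J$, which produces the term $p-2$ in Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:raise}
Let $f\in J^e$ be homogeneous of degree $\bm c$, where $\epsilon(\bm c)<e<p$. If $\partial_{k,v}f\in J^e$ for all $(k,v)$, then $f\in J^{e+1}$.
\end{lemma}

\begin{proof}
Write $f=\sum_{|\alpha|=e}\theta^\alpha w_\alpha$ with every term of degree $\bm c$. Then
\[
\partial_{k,v}f\equiv\sum_{\alpha:\,\alpha_k>0}\alpha_k\,(\theta^\alpha/\theta_k)\,x_vw_\alpha\pmod{J^e}.
\]
Since $J^{e-1}/J^e$ is free over $A$, we get $\alpha_kx_vw_\alpha=0$ in $A$ for all $\alpha$ and all $(k,v)$.

Fix $\alpha$ and let $\bm s=\deg\theta^\alpha$. As $|\bm s|=e>\epsilon(\bm c)$, some color $j$ satisfies $s_j>\max\{c_j-a_j,0\}$. Since $s_j>0$, there is $k\in\mathcal I_j$ with $0<\alpha_k<p$. Hence every variable of color $j$ annihilates $w_\alpha$ in $A$. The $j$-th coordinate of $\deg w_\alpha$ is $c_j-s_j<a_j$, so Poincar\'e duality gives $w_\alpha\in J$.
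\end{proof}

\begin{lemma}\label{lem:frob}
Let $f\in J^{\epsilon(\bm c)+1}$ be homogeneous of degree $\bm c\le p\bm a$, and suppose that $\partial_{k,v}f=0$ for all $(k,v)$. Then $f\mu\in J^{[p]}$ for every monomial $\mu$ of degree $p\bm a-\bm c$.
\end{lemma}

\begin{proof}
Define $\bm g$ by $g_j=(p-1)a_j-\max\{c_j-a_j,0\}$. Since $\bm 0\le\bm g\le(p-1)\bm a$, there is $\gamma\in\{0,\dots,p-1\}^d$ with $\deg\theta^\gamma=\bm g$. Then
\[
f\theta^\gamma\in J^{(p-1)d+1}\subseteq J^{[p]}.
\]
For each $k$, apply $\gamma_k$ derivations of the form $\partial_{k,v}$ to this element. The result is $\gamma_1!\cdots\gamma_d!\,f\nu$, where $\nu$ can be any monomial of degree $\bm g$. The factorials are units, so $f\nu\in J^{[p]}$. Finally $\bm g\le p\bm a-\bm c$, so $\mu$ is divisible by such a monomial $\nu$.
\end{proof}

We also need the usual Frobenius splitting of $R$. Choose a $\widetilde\kk^p$-linear retraction $\rho:\widetilde\kk\to\widetilde\kk^p$. Define an additive map $\phi$ on the polynomial ring by $\phi(cx^\alpha)=\rho(c)^{1/p}x^{\alpha/p}$ if $p$ divides $\alpha$, and $\phi(cx^\alpha)=0$ otherwise. It preserves $I_\Delta$, so it acts on $R$, and
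\begin{equation}\label{eq:split}
\phi(g^ph)=g\,\phi(h),\qquad\phi(J^{[p]})\subseteq J.
\end{equation}

\section{Proof of Theorem~\ref{thm:main}}

\subsection{Characteristic $p$}

\begin{proof}[Proof of Theorem~\ref{thm:main} in characteristic $p$]
We use induction on $|\bm t|$, the case $\bm t=\bm0$ being trivial. Let $u\in R_{\bm b}$ satisfy $\bm\ell^{\bm t}u\in J$, and put $f_s=\bm\ell^{\bm t}u^s$.

We claim that $f_s\in J^s$ for $1\le s\le p$. The function $s\mapsto\epsilon(s\bm b+\bm t)$ is convex, vanishes at $s=1$, and is less than $p-1$ at $s=p$. Hence
\[
\epsilon(s\bm b+\bm t)<s-1\qquad(2\le s\le p).
\]
If $f_{s-1}\in J^{s-1}$, then both $f_s=uf_{s-1}$ and $\partial_{k,v}f_s=sf_{s-1}\partial_{k,v}u$ lie in $J^{s-1}$. Lemma~\ref{lem:raise} with $e=s-1$ gives $f_s\in J^s$, which proves the claim.

All the derivations kill $f_p$, so Lemma~\ref{lem:frob} yields
\begin{equation}\label{eq:fp}
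f_p\,\mu\in J^{[p]}\qquad\text{for every monomial $\mu$ of degree $p\bm a-p\bm b-\bm t$.}
\end{equation}

As in \cite{Oba,KLS}, we now divide the exponent by $p$. Write $\bm t=p\bm t'+\bm t''$ with $0\le t''_j<p$, and put $w=\bm\ell^{\bm t'}u$. Then $f_p=\bm\ell^{\bm t''}w^p$. Let $\nu$ be any monomial of degree $\bm a-\bm b-\bm t'$. This degree is at least $\bm t''$. So for each $j$ with $t''_j>0$ we can pick a variable $x_{v_j}$ of color $j$ dividing $\nu$. Put
\[
\eta=\prod_{j:\,t''_j>0}x_{v_j}^{t''_j},\qquad\mu=\nu^p/\eta.
\]
Every monomial of $\bm\ell^{\bm t''}$ has all exponents less than $p$. Thus $\eta$ is the only one whose product with $\mu$ is a $p$-th power, and its coefficient is $1$. By \eqref{eq:split} and \eqref{eq:fp},
\[
w\nu=w\,\phi(\bm\ell^{\bm t''}\mu)=\phi(f_p\mu)\in J.
\]
Since $\nu$ was arbitrary, Poincar\'e duality gives $\bm\ell^{\bm t'}u\in J$. The pair $(\bm b,\bm t')$ satisfies the hypotheses and $|\bm t'|<|\bm t|$, so $u\in J$.
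\end{proof}

\subsection{From characteristic $p$ to characteristic $0$}

\begin{proof}[Proof of Theorem~\ref{thm:main} in characteristic $0$]
The complex $\Delta$ is a homology sphere over both $\F_p$ and $\kk$. Over either field, duality shows that $\times\bm\ell^{\bm t}$ is injective on $A_{\bm b}$ if and only if the ideal $(\theta_1,\dots,\theta_d,\bm\ell^{\bm t})$ contains $R_{\bm a-\bm b}$. In monomial bases this is the surjectivity of one matrix with entries in $\mathbb Z[\xi_{k,v}]$. A minor that is nonzero modulo $p$ is nonzero in characteristic $0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:one}]
Let $p$ be the characteristic of $\kk$ if it is positive. Otherwise choose $p$ so that $\Delta$ is a homology sphere over $\F_p$. For $\bm t=\bm a-2\bm b$ we have $\epsilon(p\bm b+\bm t)=(p-2)|\bm b|\le p-2$. So the map is injective, and its source and target have the same dimension.
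\end{proof}

\section{Examples that fail the Lefschetz property}

\subsection{Van Kampen complexes force degeneracy}

The link between Lefschetz properties and nonembeddability goes back to Kalai and Sarkaria; see \cite[Section 8]{KNN} for a balanced version. We need the following form of it.

\begin{prop}\label{prop:reduction}
Suppose that $[3]^{*r}$ is a subcomplex of a simplicial cell complex whose underlying space is a homology $(d-1)$-sphere over $\kk$. Let $\bm b\le\bm a$ with $|\bm a|=d$ and $|\bm b|=d-r$. Then there is a $\bm b$-degenerate $\bm a$-balanced homology sphere over $\kk$. Its construction does not depend on $\kk$.
\end{prop}

\begin{proof}
\emph{Step 1: subdivision.}
Let $K$ be a simplicial complex that is a subcomplex of a simplicial cell complex. Stellarly subdivide all cells $\tau\notin K$ in order of decreasing dimension, with new vertices $v_\tau$. The resulting cells are $F\cup\{v_{\tau_1},\dots,v_{\tau_l}\}$, where $F\in K$ and $F\subsetneq\tau_1\subsetneq\dots\subsetneq\tau_l$ is a chain of cells with $\tau_1\notin K$. They are determined by their vertices. So we obtain a simplicial complex with the same underlying space, in which $K$ is an induced subcomplex.

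\emph{Step 2: doubling.}
Suppose that $K=[n]*K'$ is an induced subcomplex of a homology sphere $\Delta$, and let $v\in[n]$. Glue two copies of $\Delta-v$ along $\lk_\Delta v$. This is the double along a vertex, as used for example in \cite{DO}. It is a simplicial cell complex.

The link of a cell outside $\lk_\Delta v$ is unchanged. The link of $F\in\lk_\Delta v$, including $F=\emptyset$, consists of two copies of the acyclic complex $(\lk_\Delta F)-v$ glued along $\lk_\Delta(F\cup v)$. By Mayer--Vietoris, the double is a homology $(d-1)$-sphere.

We have $K'\subseteq\lk_\Delta v$, and no vertex of $[n]$ lies in $\lk_\Delta v$. Hence the double contains $[2n-2]*K'$, and $2n-2>n$ for $n\ge3$. Alternating Steps 1 and 2, we obtain a homology $(d-1)$-sphere $\Delta$ with an induced subcomplex
\[
K=U_1*\dots*U_r,
\]
where each $U_h$ is a discrete set of at least $d+2$ vertices.

\emph{Step 3: coloring.}
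This step is an argument of Izmestiev, Klee and Novik \cite{IKN}. Give the vertices of $U_h$ the label $h$, and give all vertices outside $K$ the label $1$. Adjacent vertices can then share only the label $1$. Call a nonempty face $F$ \emph{dull} if all its labels are less than $|F|$. No face of $K$ is dull.

Let $F$ be an inclusion-maximal dull face. Every vertex of $\lk F$ has label greater than $|F|$. Stellarly subdivide $F$ and give the new vertex $z$ the label $|F|$. This label differs from those of the neighbors of $z$. A new face has the form $z\cup F'\cup G$ with $F'\subsetneq F$ and $G\in\lk F$. It is not dull if $G=\emptyset$, because of the label of $z$. It is not dull if $G\ne\emptyset$, because otherwise $F\cup G$ would be dull. So the number of dull faces drops and $K$ is untouched.

When no dull face remains, no edge has both ends labeled $1$, and the labels form a proper coloring by $[d]$. Merge the labels into $m$ colors so that color $j$ receives $a_j-b_j$ of the labels $1,\dots,r$ and $b_j$ of the others. Now $\Delta$ is $\bm a$-balanced, and the facets of $K$ have degree $\bm a-\bm b$.

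\emph{Step 4: degeneracy.}
Take any $\N^m$-graded parameters $\theta_1,\dots,\theta_d$ and any linear forms $\ell_j$ of degree $\bm e_j$, over an extension $\kk'$ of $\kk$. At most $d+1$ of these forms involve the variables of $U_h$. So there is a nonzero vector $(c_v)_{v\in U_h}$ orthogonal to the $U_h$-parts of all of them. Define a graded homomorphism
\[
\psi:\kk'[\Delta]\to\kk'[y_1,\dots,y_r]/(y_1^2,\dots,y_r^2),\qquad
\psi(x_v)=\begin{cases}c_vy_h&v\in U_h,\\0&v\notin V(K),\end{cases}
\]
where $y_h$ has the degree of the variables of $U_h$. It is well defined, because a monomial with nonzero image is supported on a face of $K$. It is surjective, and it kills every $\theta_k$ and every $\ell_j$.

Since $y_1\cdots y_r$ has degree $\bm a-\bm b$, the ideal $(\ell_1,\dots,\ell_m)$ of $A$ does not contain $A_{\bm a-\bm b}$. By Poincar\'e duality, some nonzero $u\in A_{\bm b}$ is orthogonal to this ideal. By duality again, $\ell_ju=0$ for all $j$.
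\end{proof}

\subsection{Quotients of spheres}

The complex $[3]^{*4}$ does not embed in $S^6$, but van Kampen's obstruction has order two. The next lemma embeds it in a quotient of $S^6$ by a $2$-group.

\begin{lemma}\label{lem:quotient}
For $s\ge1$, the complex $[3]^{*2s}$ is a subcomplex of a simplicial cell complex that is a homology $3s$-sphere over every field of characteristic different from $2$.
\end{lemma}

\begin{proof}
Let $\Gamma=\{\pm1\}^s$ act on the unit sphere $S^{3s}\subset(\mathbb R^3)^s\oplus\mathbb R$ by
\[
(g_1,\dots,g_s)\cdot(y_1,\dots,y_s,z)=(g_1y_1,\dots,g_sy_s,\;g_1\cdots g_s\,z).
\]
Every element has determinant $(g_1\cdots g_s)^4=1$. When $2$ is invertible, the homology of a quotient by a $2$-group is the invariant part of the homology. So $S^{3s}/\Gamma$ has the homology of $S^{3s}$. The image of a point $x$ has a neighborhood homeomorphic to the cone over $S^{3s-1}/\Gamma_x$, and the stabilizer $\Gamma_x$ preserves orientation. So the local homology is also that of a $3s$-manifold. Hence $S^{3s}/\Gamma$ is a homology sphere.

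Triangulate $S^{3s}$ as $I*\dots*I*S^0$, where $I\subset\mathbb R^3$ is the boundary of the icosahedron. The action is simplicial, and no two adjacent vertices lie in the same orbit. So the quotient is a simplicial cell complex. Since $\Gamma$ acts on the $s$ copies of $I$ independently, the image of the equator $z=0$ is the simplicial complex
\[
(I/{\pm1})*\dots*(I/{\pm1}).
\]
Each factor is the six-vertex projective plane. Its graph is complete, so it contains $[3]*[3]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Apply Lemma~\ref{lem:quotient} with $s=i-1$, followed by Step 1 above. This gives a homology $(3i-3)$-sphere containing $[3]^{*(2i-2)}$. Choose a face of $[3]^{*(2i-2)}$ with $3i-2-d$ vertices. Its link is a homology $(d-1)$-sphere containing $[3]^{*(d-i)}$. Now apply Proposition~\ref{prop:reduction}.
\end{proof}

\section{Examples for a given odd prime}

Theorem~\ref{thm:sharp} will follow from an embedding theorem.

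\begin{theorem}\label{thm:embed}
Let $p$ be an odd prime, $n\ge2$, and $2\le r\le(p-1)(n-1)+1$. Then $[3]^{*r}$ is a subcomplex of a homology $(n+r)$-sphere over $\F_p$.
\end{theorem}

We build the complement of the van Kampen complex in the link of each of its faces, first up to homotopy and then as a manifold. The obstructions vanish by averaging over symmetric groups of order prime to $p$, an idea in the spirit of \"Ozaydin \cite{Oz}. Throughout this section, homology has coefficients in $\Lambda=\mathbb Z_{(p)}$.

\subsection{An exact complex}

Let $K=[3]^{*(r+1)}$. The \emph{level} of a face $G$ is $q(G)=r+1-|G|$, so that $\lk_KG=[3]^{*q(G)}$. Orient the faces by the order of the join factors, and write $[G':G]$ for the incidence numbers.

Let $L=\Lambda^3/(1,1,1)$, with standard generators $\lambda_1,\lambda_2,\lambda_3$. Put $C_G=L^{\otimes q(G)}$, with one tensor factor for each join factor that $G$ misses. Inserting $\lambda_v$ defines a map $C_{G\cup v}\to C_G$. For a functor $T$ from finitely generated free $\Lambda$-modules to $\Lambda$-modules, put
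\[
\mathcal C^q(T)=\bigoplus_{q(G)=q}T(C_G),\qquad(\delta y)_G=\sum_{G'}[G':G]\,y_{G'},
\]
where $y_{G'}$ is mapped into $T(C_G)$. This is a complex in degrees $0,\dots,r+1$. Recall that $T$ has \emph{degree less than $w$} if its $w$-th cross-effect vanishes \cite{EM}.

\begin{lemma}\label{lem:exact}
If $T(0)=0$ and $T$ has degree less than $p$, then $\mathcal C^\bullet(T)$ is exact in degrees $1,\dots,r$.
\end{lemma}

\begin{proof}
For $T(U)=U^{\otimes w}$, the complex is the $(r+1)$-st tensor power of
\[
\Lambda^3\to L^{\otimes w},\qquad e_v\mapsto\lambda_v^{\otimes w}.
\]
This map is a split surjection for $w=1$ and a split injection for $w\ge2$. So the complex is chain homotopy equivalent to one concentrated in degree $0$ or $r+1$. The lemma follows for the direct summands of $Q\otimes U^{\otimes w}$, where $Q$ is any $\Lambda$-module.

Now let $T$ have degree at most $w$, where $1\le w<p$. Its $w$-th cross-effect $T_w$ is additive in each variable, so $T_w(U,\dots,U)\cong Q\otimes U^{\otimes w}$ for some $Q$. The sum and diagonal maps induce
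\[
T_w(U,\dots,U)\to T(U)\to T_w(U,\dots,U),
\]
and the composite is $\sum_{\sigma\in S_w}\sigma$. Since $w!$ is a unit, $T_w(U,\dots,U)_{S_w}$ is a direct summand of both $T(U)$ and $Q\otimes U^{\otimes w}$. Its complement in $T$ has degree less than $w$, and we conclude by induction on $w$.
\end{proof}

\subsection{The complements up to homotopy}

For a free $\Lambda$-module $U$, let $M(U)$ be a wedge of $p$-local $n$-spheres with $H_n(M(U))=U$. This is a functor to the pointed homotopy category. By Hilton's theorem \cite{Hil}, the functor $U\mapsto\pi_kM(U)$ has degree less than $p$ when $k\le p(n-1)$. Indeed, a Whitehead product of at least $p$ classes of dimension $n$ has dimension at least $p(n-1)+1$.

\begin{lemma}\label{lem:spaces}
There are spaces $E_G\simeq M(C_G)$ for $q(G)\le r$, with compatible inclusions $E_{G'}\subseteq E_G$ for $G'\supseteq G$ that induce the maps $C_{G'}\to C_G$.
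\end{lemma}

\begin{proof}
We build a pointed $p$-local CW complex with one cell $e_G$ of dimension $n+q(G)$ for each face $G$ of level at most $r$. The cell $e_G$ is attached to the cells $e_{G'}$ with $G'\supsetneq G$, and has cellular boundary
\[
z_G=\sum_{G'}[G':G]\,e_{G'}.
\]
For any face $H$, let $X_H^j$ consist of the base point and the cells $e_G$ with $G\supseteq H$ and $q(G)\le j$. We will take $E_G=X_G^{q(G)}$. Its reduced cellular chain complex is a tensor power of the diagonal map $\Lambda\to\Lambda^3$. So its reduced homology is $C_G$ in dimension $n$, as required. For the same reason, if $1\le j<q(H)$, the reduced homology of $X_H^j$ consists of $C_H$ in dimension $n$ and a free module in dimension $n+j$. The latter is spanned by the $z_G$ with $G\supseteq H$ and $q(G)=j+1$.

We prove the following statement for $0\le j\le r-2$.
\begin{quote}
$(*_j)$ The cells of level at most $j$ are attached, and for the faces $G$ of level $j+1$ there are classes $\alpha_G\in\pi_{n+j}(X_G^j)$ with Hurewicz image $z_G$ such that $\delta\alpha=0$.
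\end{quote}
Here $\delta\alpha=0$ means that $\sum_G[G:H]\alpha_G=0$ in $\pi_{n+j}(X_H^j)$ whenever $q(H)=j+2$. The statement $(*_0)$ follows from the Hurewicz theorem.

Assume $(*_{j-1})$, where $1\le j\le r-1$, and attach the cells of level $j$ along the given classes. Let $q(G)=j+1$, and view $z_G$ as an element of
\[
H_{n+j}(X_G^j,X_G^{j-1})=\pi_{n+j}(X_G^j,X_G^{j-1}).
\]
Its boundary in $\pi_{n+j-1}(X_G^{j-1})$ vanishes by $(*_{j-1})$. Hence $z_G$ is the Hurewicz image of some $\alpha_G\in\pi_{n+j}(X_G^j)$. If $j=r-1$, we attach the cells of level $r$ along these classes and are done.

Suppose that $j\le r-2$. For $q(H)>j$, all the homology of $X_H^j$ is free and spherical. So $X_H^j$ is homotopy equivalent to the wedge of $M(C_H)$ and some $p$-local $(n+j)$-spheres. The kernel of its Hurewicz map in dimension $n+j$ is therefore naturally $T(C_H)$, where $T=\pi_{n+j}M$. Since $\delta z=0$, the element $\delta\alpha$ is a cocycle in $\mathcal C^{j+2}(T)$. We have
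\[
n+j\le n+r-2\le p(n-1),
\]
so Lemma~\ref{lem:exact} gives $y\in\mathcal C^{j+1}(T)$ with $\delta y=\delta\alpha$. Replacing $\alpha$ by $\alpha-y$ proves $(*_j)$.
\end{proof}

\subsection{The complements as manifolds}

All manifolds below are compact, smooth and stably framed. They may have corners, which are rounded or reintroduced in the usual way. A \emph{$\Lambda$-equivalence} is a map inducing an isomorphism on homology with coefficients in $\Lambda$. We use the simply connected case of Wall's $\pi$--$\pi$ theorem \cite[Theorem 3.3]{Wall}, in its version with coefficients.

\begin{theorem}[\cite{And,TW}]\label{thm:pipi}
Let $V$ be a manifold of dimension at least $6$ with $\partial V=P\cup W$ and $P\cap W=\partial P=\partial W$. Let $f:(V;P,W)\to(Y;Y_0,Y_1)$ be a map to a CW triad in which $Y$ and $Y_1$ are simply connected. Assume that $f_*[V]$ makes this triad a Poincar\'e triad over $\Lambda$, and that $f$ restricts to a homotopy equivalence $(P,\partial P)\to(Y_0,Y_0\cap Y_1)$. Then $f$ is framed bordant, relative to $P$, to a map for which $V\to Y$ and $W\to Y_1$ are $\Lambda$-equivalences.
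\end{theorem}

\begin{lemma}\label{lem:manifolds}
For $q(G)\le r$ there are manifolds $W_G$ of dimension $n+q(G)$ and compatible $\Lambda$-equivalences $f:W_G\to E_G$ such that
\[
\partial W_G=\bigcup_{G'\supsetneq G}W_{G'},\qquad W_G\cap W_{G'}=W_{G\cup G'}.
\]
The intersection is understood to be empty if $G\cup G'\notin K$.
\end{lemma}

\begin{proof}
We use induction on $q=q(G)$. Along with $W_G$ we construct a $\Lambda$-acyclic manifold $V_G$ of dimension $n+q+1$, such that $V_G\cap V_{G'}=V_{G\cup G'}$ and
\[
\partial V_G=P_G\cup W_G,\qquad\text{where }P_G=\bigcup_{G'\supsetneq G}V_{G'}\text{ and }P_G\cap W_G=\partial W_G.
\]
The $V_{G'}$ are faces of $V_G$, and their framings agree with that of $V_G$ up to the incidence signs. Once the levels below $q$ are constructed, we have the $(n+q)$-manifold $P_G$ and the map $f:\partial P_G\to E_G$. For $q\le2$ we take $V_G$ to be a disc.

\emph{Levels $0$ and $1$.}
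At level $0$, let $W_G=S^n$ and let $f$ be the localization map. At level $1$, $P_G$ consists of three discs. Embed them in $S^{n+1}=\partial V_G$ and let $W_G$ be the closure of the complement. Since $\lambda_1+\lambda_2+\lambda_3=0$, the map $f$ extends over $W_G$, and the extension is a $\Lambda$-equivalence.

\emph{Level $2$.}
Here $P_G$ is a thickening of the graph $[3]*[3]$, so it is a boundary connected sum of four copies of $S^1\times D^{n+1}$. Embed it in $S^{n+2}=\partial V_G$ in the standard way, twisting the handles so that the framings agree. This is possible because $\pi_1SO(n+1)\to\pi_1SO$ is onto. The complement $W_G$ is a boundary connected sum of four copies of $S^n\times D^2$. Up to homotopy, it arises from $\partial W_G$ by attaching four $2$-cells and one $(n+2)$-cell.

The map $f$ extends over the $2$-cells, and the remaining obstruction lies in $\pi_{n+1}(E_G)$. For $n\ge3$ this group is zero, since $p$ is odd. For $n=2$ it is spanned by Whitehead products, again since $p$ is odd. In that case, changing the extension on the $h$-th $2$-cell by $y\in\pi_2(E_G)$ changes the obstruction by $\pm[y,s_h]$, where $s_h$ is the image of the $h$-th sphere $S^2\times\mathrm{pt}$. The $s_h$ span $C_G$, so the obstruction can be made zero. The resulting map $H_n(W_G)\to C_G$ is a surjection of free modules of rank $4$. Hence $f$ is a $\Lambda$-equivalence.

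\emph{Level $q\ge3$: surgery.}
Suppose we have any manifold $V$ with $\partial V=P_G\cup W$, together with an extension $W\to E_G$ of $f$. Let $Y_0=P_G$, let $Y_1$ be the mapping cylinder of $f:\partial P_G\to E_G$, and let $Y$ be the cone over $Y_0\cup Y_1$. We obtain a map of triads $(V;P_G,W)\to(Y;Y_0,Y_1)$.

The cover of $P_G$ by the $V_{G\cup v}$ has nerve $\lk_KG$, and its nonempty intersections are acyclic. So $P_G$ has the homology of $[3]^{*q}$. By duality, $H_*(P_G,\partial P_G)$ consists of $\Lambda$ in dimension $n+q$ and a free module of rank $2^q$ in dimension $n+1$. The map
\[
H_{n+1}(P_G,\partial P_G)\to H_n(E_G)=C_G
\]
is onto, because the discs $V_\sigma$ of level $0$ map to generators. Comparing ranks shows that it is bijective. Thus $Y_0\cup Y_1$ has the homology of $S^{n+q}$, generated by the image of $[\partial V]$.

It follows that $(Y,Y_0\cup Y_1)$ and $(Y_0,\partial P_G)$ satisfy Poincar\'e duality over $\Lambda$. By the five lemma, so does $(Y_1,\partial P_G)$. Theorem~\ref{thm:pipi} now turns $(V,W)$ into the required pair $(V_G,W_G)$ by a bordism relative to $P_G$.

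\emph{Level $q\ge3$: existence of $V$.}
A manifold $V$ as above exists exactly when the framed bordism class
\[
\beta_G=[P_G,f]\in\Omega^{\mathrm{fr}}_{n+q}(\operatorname{cone}E_G,E_G)\cong C_G\otimes\pi^s_{q-1}
\]
vanishes. Here $\pi^s_*$ denotes the stable stems. For $q=3$ the group is zero, since $\pi_2^s=\mathbb Z/2$.

Let $q\ge4$. We first check that $\delta\beta=0$. Let $H$ have level $q+1$, and write $\langle F\rangle$ for the geometric simplex on $F$. Take the products $\langle F\rangle\times V_{H\cup F}$ for $F\in\lk_KH$ with $|F|\ge2$, and glue them along the subspaces $\langle F'\rangle\times V_{H\cup F}$ with $F'\subseteq F$. The result is a framed manifold. Its boundary consists of the disjoint pieces $\{v\}\times P_{H\cup v}$, with signs $[H\cup v:H]$, and of the union of the $\langle F\rangle\times W_{H\cup F}$, which maps to $E_H$. Hence $(\delta\beta)_H=0$.

Lemma~\ref{lem:exact}, applied to $T(U)=U\otimes\pi^s_{q-1}$, gives $\beta=\delta\gamma$. For each $G'$ of level $q-1$, add to $(V_{G'},W_{G'})$ a disjoint representative of $-\gamma_{G'}$. This makes every $\beta_G$ zero. Since $q-1\ge3$, the surgery step restores the homological conditions on $(V_{G'},W_{G'})$. It does so by a bordism relative to $P_{G'}$, so the $\beta_G$ remain zero. This completes the induction.
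\end{proof}

\subsection{Assembling the sphere}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
Fix a vertex $v_0$ of $K$. Replace $K$ by $\lk_Kv_0=[3]^{*r}$, and write $W_G$ and $C_G$ for the former $W_{G\cup v_0}$ and $C_{G\cup v_0}$. Then $W_G$ is defined for all $G\in K$, including $G=\emptyset$, and has dimension $n+r-|G|$. Triangulate $W_\emptyset$ so that each $W_G$ is a subcomplex, and put
\[
\Delta=\{G\cup\tau:\ G\in K,\ \tau\in W_G\}.
\]
This is an $(n+r)$-dimensional simplicial complex containing $K$.

The link of a face $F\cup\tau$ consists of the sets $(H\setminus F)\cup\tau'$ with $H\supseteq F$, $\tau\in W_H$ and $\tau'\in\lk_{W_H}\tau$. Filter its augmented chain complex by $|H|$. The first page of the resulting spectral sequence is
\[
\bigoplus_{H\supseteq F,\ \tau\in W_H}\widetilde H_{*-|H\setminus F|}(\lk_{W_H}\tau).
\]

Suppose that $\tau\ne\emptyset$, and let $G$ be the largest face with $\tau\in W_G$. Then $\lk_{W_G}\tau$ is a sphere of dimension $n+r-|G|-|\tau|$, while $\lk_{W_H}\tau$ is a ball for $H\subsetneq G$. So the first page is a single copy of $\Lambda$, in dimension $n+r-|F|-|\tau|$.

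Suppose that $\tau=\emptyset$. Then the first page is $\bigoplus_{H\supseteq F}C_H$ with differential $\delta$. This is a tensor power of $\Lambda^3\to L$. Its homology is a single copy of $\Lambda$, supported on the facets $H$, and hence in dimension $n+r-|F|$.

In both cases the link has the homology of a sphere of the correct dimension over $\Lambda$, and therefore over $\F_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The inequalities $2i<d\le p(i-2)+3$ force $i\ge3$. Put $n=i-1$ and $r=d-i$. Then $2\le r\le(p-1)(n-1)+1$ and $n+r=d-1$. By Theorem~\ref{thm:embed}, $[3]^{*r}$ lies in a homology $(d-1)$-sphere over $\F_p$, which is also one over $\kk$. Apply Proposition~\ref{prop:reduction}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:range}]
The positive statements are Theorem~\ref{thm:main} with $m=t=1$, and Corollary~\ref{cor:one}. The negative statement in (i) is vacuous for $p=2$ and is Theorem~\ref{thm:sharp} for odd $p$. For the negative statement in (ii), apply Theorem~\ref{thm:sharp} with a prime $p\ge d$.
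\end{proof}

\end{document}
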